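\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rrk}{rrk}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
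\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Non-commutative crepant resolutions for quiver varieties]{Non-commutative crepant resolutions for quiver varieties, character varieties and moduli of sheaves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a conical Nakajima quiver variety admits a non-commutative crepant resolution, in the sense of Van den Bergh, if and only if it admits a projective symplectic resolution. We also prove that the singular factorial moduli spaces of sheaves on K3 and abelian surfaces studied by Kaledin, Lehn and Sorger have no non-commutative crepant resolution, even formally locally, and likewise for the corresponding character varieties. More precisely, if the Mukai vector has divisibility $n$, then every \emph{twisted} non-commutative crepant resolution has Schur index divisible by $n$. The obstruction is the monodromy action on the Grothendieck group of a smoothing of a transverse slice.
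\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A non-commutative crepant resolution (NCCR) of a normal Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M$ a non-zero reflexive module, which has finite global dimension and is Cohen--Macaulay over $R$. The notion is due to Van den Bergh \cite{VdB}. Kaledin \cite{Ka} proved that a projective symplectic resolution gives rise to an NCCR, \'etale locally on the base. The converse fails: a finite quotient $V/G$, with $G\subset\operatorname{Sp}(V)$, always has an NCCR, namely the skew group algebra, and seldom has a symplectic resolution.

Besides finite quotients, the best known symplectic singularities without symplectic resolutions are moduli spaces attached to divisible numerical data. Kaledin, Lehn and Sorger \cite{KLS} treated sheaves on K3 and abelian surfaces. Bellamy and Schedler \cite{BS,BS2} treated quiver varieties and character varieties of closed surfaces, and Schedler and Tirelli \cite{ST} treated multiplicative quiver varieties. In each case the obstruction comes from singularities which are factorial and terminal. This does not decide whether an NCCR exists. For instance, the quotient of $\C^2\oplus\C^2$ by the binary icosahedral group is factorial and terminal, and it has an NCCR.

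There are positive results for neighbouring problems. \v Spenko and Van den Bergh constructed NCCRs, or twisted versions of them, for many quotients of vector spaces by reductive groups \cite{SV}, and for Hamiltonian reductions by tori \cite{SV2}. P\u adurariu and Toda \cite{PT} constructed twisted categorical analogues of crepant resolutions for the moduli spaces of \cite{KLS}. On the negative side, Dao \cite{Dao} found obstructions to NCCRs for certain isolated hypersurface and complete intersection singularities. To our knowledge, the existence of an NCCR has not been decided for the factorial moduli spaces above. We show that they have none, and we bound from below the amount of twisting that a substitute would need.

\subsection{Summary of results on moduli of sheaves and character varieties}
Varieties are over $\C$. A \emph{twisted} NCCR is defined like an NCCR, but its generic fibre may be any central simple algebra (Definition \ref{d:nccr}). Its \emph{index} is the Schur index of that algebra. An NCCR has index one.

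\begin{thm}\label{t:k3}
Let $S$ be a projective K3 or abelian surface, let $v$ be a primitive positive Mukai vector with $\langle v,v\rangle\geq2$, and let $n\geq2$. Let $X$ be the moduli space of semistable sheaves with Mukai vector $nv$, for a polarisation which is generic with respect to $nv$.
\begin{itemize}
\item If $n=2$ and $\langle v,v\rangle=2$, then every complete local ring of $X$ has an NCCR.
\item In all other cases, let $F$ be a stable sheaf with Mukai vector $v$. Then every twisted NCCR of the complete local ring of $X$ at $F^{\oplus n}$ has index divisible by $n$. In particular, no Zariski, \'etale or formal neighbourhood of this point has an NCCR.
\end{itemize}
\end{thm}

The first case is O'Grady's. It follows from known results and is included for comparison.

\begin{thm}\label{t:char}
Let $g,n\geq2$, and let $X=\Hom(\pi_1(C),\GL_n)/\!/\GL_n$, where $C$ is a compact Riemann surface of genus $g$. If $(g,n)=(2,2)$, every complete local ring of $X$ has an NCCR. Otherwise, every twisted NCCR of the complete local ring at the trivial representation has index divisible by $n$, and $X$ has no NCCR.
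\end{thm}

\subsection{Quiver varieties with one vertex}
Both theorems reduce to a statement about the cone
\[
\mm(g,n):=\Big\{(A_1,B_1,\dots,A_g,B_g)\in\operatorname{Mat}_n(\C)^{2g}\ \Big|\ \sum_{k=1}^g[A_k,B_k]=0\Big\}\big/\!\!\big/\GL_n .
\]

\begin{thm}\label{t:loop}
Let $g,n\geq2$ with $(g,n)\neq(2,2)$. Every twisted NCCR of the complete local ring of $\mm(g,n)$ at the origin has index divisible by $n$.
\end{thm}

The proof takes place along the locus of diagonal matrices. The transverse singularity there is hypertoric, and the symmetric group $S_n$ acts on it by monodromy. A twisted NCCR restricts to the slice and then lifts to its standard smoothing. We show that its indecomposable projective modules form a basis of the rational Grothendieck group of the smooth locus of that deformation. The monodromy permutes this basis, and a character computation shows that an $n$-cycle acts freely on it. Hence every invariant class has rank divisible by $n$.

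Several ingredients come from earlier work. Lifting a bundle when the first two cohomology groups of its endomorphisms vanish is the method of Grothendieck's local Lefschetz theory, used in higher rank by \v Cesnavi\v cius \cite{Ce} and for tilting bundles by Kaledin \cite{Ka}. Localisation sequences of Grothendieck groups were applied to non-commutative resolutions by Dao, Iyama, Takahashi and Vial \cite{DITV}. The character computation uses a basis of Dahmen and Micchelli \cite{DM}, indexed by the lattice points of a shifted zonotope. These are the windows of \cite{SV,HS}, and our shift corresponds to a weight coprime to $n$, as in \cite{PT}.

\subsection{General quivers and dimension vectors}
Let $Q$ be a finite quiver, possibly with loops, and let $\alpha\in\N^{Q_0}$. Write $\mm_0(Q,\alpha)$ for the affine quiver variety with zero parameters, and put $p(\alpha)=1-\frac12(\alpha,\alpha)$, where $(-,-)$ is the Cartan form. Framed quiver varieties are included, by adding a vertex. The canonical decomposition of $\alpha$ is recalled in Section \ref{ss:quiver}.

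\begin{thm}\label{t:quiver}
The following are equivalent:
\begin{itemize}
\item[(a)] $\mm_0(Q,\alpha)$ has an NCCR;
\item[(b)] $\mm_0(Q,\alpha)$ has a projective symplectic resolution;
\item[(c)] every summand in the canonical decomposition of $\alpha$ is either indivisible or of the form $2\beta$ with $p(\beta)=2$.
\end{itemize}
\end{thm}

The equivalence of (b) and (c) is due to Bellamy and Schedler, and (b) implies (a) by Kaledin's theorem. We prove that (a) implies (c). This needs one more step than Theorems \ref{t:k3} and \ref{t:char}, because there need not be a simple representation whose dimension vector properly divides a given summand. We first carry the NCCR to a deformation of the variety, where such a representation exists.

\subsection{Outline of the paper}
Section \ref{s:nccr} contains the definitions and a lifting lemma. Section \ref{s:hyper} studies twisted NCCRs of the hypertoric slice. Theorems \ref{t:k3}, \ref{t:char} and \ref{t:loop} are proved in Section \ref{s:loop}, and Theorem \ref{t:quiver} in Section \ref{s:general}. Section \ref{s:open} poses two questions.

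\section{Non-commutative crepant resolutions}\label{s:nccr}

\subsection{Definitions and base change}
All commutative rings are Noetherian $\Q$-algebras of finite Krull dimension, and modules are finitely generated. We abbreviate ``maximal Cohen--Macaulay'' to MCM. An NCCR of an affine variety means one of its coordinate ring.

\begin{defn}[\cite{VdB,SV}]\label{d:nccr}
Let $R$ be a normal Cohen--Macaulay domain. A \emph{twisted NCCR} of $R$ is a non-zero module-finite $R$-algebra $\Lambda$ such that:
\begin{itemize}
\item[(i)] $\Lambda$ is an MCM $R$-module;
\item[(ii)] $\Lambda_\fp$ is an Azumaya $R_\fp$-algebra for every prime $\fp$ of height at most one;
\item[(iii)] $\Lambda_\fp$ has finite global dimension for every prime $\fp$.
\end{itemize}
It is an \emph{NCCR} if $\Lambda\cong\End_R(M)$ with $M$ reflexive, in which case (ii) is automatic.
\end{defn}

Every $\Lambda$-module has a finite projective resolution. Indeed, the loci where its successive syzygies fail to be projective form a descending chain of closed sets with empty intersection.

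Let $F$ be the fraction field of $R$. Then $\Lambda\otimes_RF$ is central simple, of dimension $e^2$ say, and we write $\ind\Lambda$ for its Schur index. The \emph{reduced rank} of a $\Lambda$-module $N$ is
\[
\rrk N:=\frac1e\dim_F(N\otimes_RF).
\]
It is an integer multiple of $\ind\Lambda$, and it equals $\ind\Lambda$ when $N\otimes_RF$ is simple. By taking a resolution of such an $N$, we see that
\begin{equation}\label{e:gcd}
\ind\Lambda=\gcd\{\rrk P\mid P\text{ a projective }\Lambda\text{-module}\}.
\end{equation}

By an \emph{unramified extension} of a local ring $(R,\fm)$ we mean a flat local homomorphism $R\to R'$ such that $\fm R'$ is the maximal ideal of $R'$. The residue field extension $k\subset K$ is arbitrary. By Cohen's structure theorem, the completion of $R'$ is $\widehat R\,\widehat\otimes_kK$. Consequently, any two unramified extensions of $R$ have a common unramified extension.

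\begin{lem}\label{l:basic}
Let $\Lambda$ be a twisted NCCR of $R$.
\begin{itemize}
\item[(a)] $\Lambda$ is Azumaya over the regular locus of $R$.
\item[(b)] If $R'$ is a normal unramified extension of $R_\fp$, then $\Lambda\otimes_RR'$ is a twisted NCCR of $R'$, and its index divides $\ind\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Over the regular locus $\Lambda$ is locally free. There $\Lambda\otimes_R\Lambda^{\mathrm{op}}\to\End_R(\Lambda)$ is a map of vector bundles of equal rank which is invertible in codimension one, so it is invertible. This proves (a).

In (b), conditions (i) and (ii) ascend by flatness. The global dimension of a module-finite algebra over a local ring is the projective dimension of its largest semisimple quotient. In characteristic zero this quotient commutes with extension of the residue field, so (iii) ascends too. Under a field extension, the Schur index is replaced by one of its divisors.
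\end{proof}

We use the following existence theorem. Kaledin constructs a tilting bundle \cite[Theorems 1.4 and 1.8]{Ka}, and the endomorphism algebra of a tilting bundle on a crepant resolution is an NCCR; see \cite{IW}.

\begin{thm}[Kaledin]\label{t:kaledin}
Let $X$ be a normal variety with a projective symplectic resolution. Then every complete local ring of $X$ has an NCCR. If $X$ is affine with a $\C^\times$-action of positive weights, then $X$ has an NCCR.
\end{thm}

\subsection{Lifting to a deformation}
Let $\wt R$ be complete with respect to an ideal $\ft$ generated by a regular sequence $t_1,\dots,t_r$. Assume that $R=\wt R/\ft$ is a normal Cohen--Macaulay domain, so that $\wt R$ is one as well. Let $\mathcal U$ be a Noetherian separated $\wt R$-scheme, and let $U\subset\mathcal U$ be the subscheme defined by $\ft$. Assume that $t_1,\dots,t_r$ is a regular sequence in the local rings of $\mathcal U$ at the points of $U$.

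\begin{lem}\label{l:lift}
Let $\Lambda$ be a twisted NCCR of $R$. Suppose that $\A$ is an Azumaya algebra on $U$ with
\[
H^0(U,\A)=\Lambda,\qquad H^1(U,\A)=H^2(U,\A)=0 .
\]
\begin{itemize}
\item[(a)] There is a twisted NCCR $\wt\Lambda$ of $\wt R$, on which $t_1,\dots,t_r$ is a regular sequence, such that $\wt\Lambda/\ft\wt\Lambda=\Lambda$. Its index divides $\ind\Lambda$.
\item[(b)] Suppose that $\sigma$ acts compatibly on $\wt R$ and $\mathcal U$ and preserves $\ft$. Then the $\sigma$-semilinear automorphism of $\Lambda$ given by any isomorphism $\sigma^*\A\cong\A$ lifts to a $\sigma$-semilinear automorphism of $\wt\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Let $U_j\subset\mathcal U$ be defined by $\ft^{j+1}$. The ideal of $U_{j-1}$ in $U_j$ is a free $\OO_U$-module on the monomials of degree $j$ in the $t_i$. Azumaya algebras of degree $e$ correspond to torsors under the smooth group $\PGL_e$, and the adjoint bundle of $\A$ is $\A/\OO_U$. The obstruction to lifting the algebra from $U_{j-1}$ to $U_j$ therefore lies in a sum of copies of $H^2(U,\A/\OO_U)$. The obstruction to lifting an isomorphism lies in a sum of copies of $H^1(U,\A/\OO_U)$. The reduced trace makes $\A/\OO_U$ a direct summand of $\A$, so both groups vanish. We obtain compatible Azumaya algebras $\A_j$ on $U_j$ and, in case (b), compatible isomorphisms $\sigma^*\A_j\cong\A_j$.

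Put $\wt\Lambda=\varprojlim H^0(U_j,\A_j)$; part (b) is then clear. The transition maps are surjective because $H^1(U,\A)=0$. Hence $\wt\Lambda$ is complete for a filtration whose associated graded algebra is $\Lambda[t_1,\dots,t_r]$. As a module over $\operatorname{gr}_\ft\wt R=R[t_1,\dots,t_r]$, this is generated by finitely many elements of degree zero. It follows that $\wt\Lambda$ is finite over $\wt R$, that the filtration is the $\ft$-adic one, and that $t_1,\dots,t_r$ is regular on $\wt\Lambda$ with quotient $\Lambda$.

Every maximal ideal of $\wt R$ contains $\ft$, so $\wt\Lambda$ is MCM. Condition (iii) follows from the standard fact that
\begin{equation}\label{e:gldim}
\operatorname{gl.dim}\Gamma/t\Gamma<\infty\quad\Longrightarrow\quad\operatorname{gl.dim}\Gamma<\infty
\end{equation}
when $t$ is a central non-zero-divisor in the Jacobson radical of a Noetherian ring $\Gamma$.

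For (ii), let $\fp\subset\wt R$ have height at most one. A minimal prime $\mathfrak q$ over $\fp+\ft$ defines a prime of height at most one in $R$. Thus $R_{\mathfrak q}$ and $\wt R_{\mathfrak q}$ are regular, and $\wt\Lambda_{\mathfrak q}$ is free with central simple fibre. So $\wt\Lambda$ is Azumaya at $\mathfrak q$, and hence at $\fp$.

Finally, projective $\Lambda$-modules lift to $\wt\Lambda$, by lifting idempotents. Reduced ranks are preserved, since the lifts are free over the regular local ring $\wt R_\ft$. Now \eqref{e:gcd} gives the assertion about the index.
\end{proof}

\section{The hypertoric singularity of a complete graph}\label{s:hyper}
Throughout this section $g,n\geq2$ and $(g,n)\neq(2,2)$. Put $m=2g-2$, so that $m(n-1)\geq4$.

\subsection{The singularity and its deformation}
Let $V$ be the space of tuples $(A_2,B_2,\dots,A_g,B_g)$ of $n\times n$ matrices with zero diagonal. The diagonal torus $T\subset\PGL_n$ and the group $S_n$ act on $V$ by conjugation. The moment map for $T$ has components
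\[
t_i=\Big(\sum_{k=2}^g[A_k,B_k]\Big)_{ii}\in\C[V]^T,\qquad t_1+\dots+t_n=0 .
\]
Put $Y=Y_n:=\Spec\C[V]^T/(t_1,\dots,t_{n-1})$.

The letter $I$ will always denote a proper non-empty subset of $\{1,\dots,n\}$. Let $V_I\subset V$ be the subspace where the $(i,j)$ entries of all $m$ matrices vanish for $i\in I$ and $j\notin I$. Put $V^s=V\setminus\bigcup_IV_I$. A point lies in $V^s$ exactly when the directed graph of its non-zero entries is strongly connected. By the Hilbert--Mumford criterion, $V^s$ is the stable locus, and $T$ acts freely on it. Hence $V^s$ is the preimage of a smooth open subset $V^s/T\subset V/\!/T$, over which it is a principal $T$-bundle.

\begin{lem}\label{l:geom}
\begin{itemize}
\item[(a)] The sequence $t_1,\dots,t_{n-1}$ is regular in $\C[V]^T$.
\item[(b)] The function $t_I:=\sum_{i\in I}t_i$ vanishes on $V_I$.
\item[(c)] $Y$ is normal and Cohen--Macaulay. The open subset $Y\cap(V^s/T)$ is smooth, and its complement has codimension at least six.
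\end{itemize}
\end{lem}

\begin{proof}
Set all coordinates equal to zero except $(A_2)_{in}$ and $(B_2)_{ni}$ for $i<n$. Then $t_1,\dots,t_{n-1}$ become monomials in disjoint sets of variables. So they form a regular sequence in $\C[V]$, and taking invariants gives (a).

In $t_I$, the terms involving two indices in $I$ cancel. Each remaining term contains an entry in a position $(i,j)$ with $i\in I$ and $j\notin I$. This gives (b).

The ring $\C[V]^T$ is Cohen--Macaulay by Hochster's theorem. By (a), so is $Y_n$, and $\dim Y_n=mn(n-1)-2(n-1)$. This formula holds for every $n\geq1$. The moment map is smooth where $T$ acts freely, so $Y\cap(V^s/T)$ is smooth. A point of $V_I$ has the same image in $V/\!/T$ as its block diagonal part. The complement of $Y\cap(V^s/T)$ is thus covered by images of products $Y_a\times Y_b$ with $a+b=n$ and $a,b\geq1$. These have codimension at least $2mab-2\geq6$. Normality follows from Serre's criterion.
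\end{proof}

Fix a field $K\supset\C$. Let $\wt R$ be the completion of $K[V]^T$ at the origin, and put $\ft=(t_1,\dots,t_{n-1})$ and $R=\wt R/\ft$. Let $\Omega\subset\Spec\wt R$ be the preimage of $V^s/T$, and put $U=\Omega\cap\Spec R$. Both $\Omega$ and $U$ are regular.

Let $\sigma\in S_n$ be the cycle $(1\,2\,\cdots\,n)$. We let it act on $\wt R$ through its action on $V$ together with some chosen automorphism of $K$ over $\C$. It preserves $\ft$ and $\Omega$.

\subsection{The Grothendieck group of the smooth locus}
Let $\mathsf Q=\{\chi\in\Z^n\mid\sum\chi_i=0\}$ be the character lattice of $T$. We identify $\Z[\mathsf Q]$ with the degree zero part of $\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, and put
\[
f_I=\prod_{i\in I,\ j\notin I}(1-x_i/x_j)^m .
\]

\begin{prop}\label{p:K}
There is an isomorphism $K_0(\Omega)\cong\Z[\mathsf Q]/(f_I)_I$, under which $\sigma$ permutes the variables cyclically.
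\end{prop}

\begin{proof}
The ring $B=K[V]\otimes_{K[V]^T}\wt R$ is graded by $\mathsf Q$, with $B_0=\wt R$. It has a unique maximal graded ideal. This ideal is generated by the coordinates on $V$, which form a regular sequence, and the quotient is $K$. Hence every graded $B$-module has a finite graded free resolution, and the Grothendieck group of graded $B$-modules is $\Z[\mathsf Q]$. The same holds for the quotient $B_I$ of $B$ by the coordinates vanishing on $V_I$.

Coherent sheaves on $\Omega$ form the Serre quotient of the category of graded $B$-modules by those supported over $\bigcup_IV_I$. Each of the latter has a finite filtration whose factors are modules over the rings $B_I$. By the localisation sequence, $K_0(\Omega)$ is the quotient of $\Z[\mathsf Q]$ by the ideal generated by the classes $[B_I]$. The Koszul complex shows that $[B_I]$ is $f_I$, up to a unit.
\end{proof}

We recall the theorem of Dahmen and Micchelli \cite{DM}; see also \cite[Chapter 13]{DP}. Let $\Xi$ be a finite list of non-zero vectors in a lattice $L$ which spans $L_{\mathbb R}$. Call a hyperplane \emph{admissible} if it is spanned by members of $\Xi$. Let $J\subset\Q[L]$ be the ideal generated by the products $\prod_{a\in\Xi\setminus H}(1-x^a)$, for admissible $H$, and let $Z=\sum_{a\in\Xi}[0,1]a$. Suppose that $w\in L_{\mathbb R}$ lies on no translate of an admissible hyperplane by a vector of $L$. Then the monomials $x^\chi$ with $\chi\in L\cap(w+Z)$ form a basis of $\Q[L]/J$.

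\begin{prop}\label{p:trace}
The ring $K_0(\Omega)_\Q$ is local Artinian. The action of $\sigma$ on it satisfies $\sigma^n=1$, and $\sigma^j$ has trace zero for $0<j<n$.
\end{prop}

\begin{proof}
Write $\Q[x_1^{\pm1},\dots,x_n^{\pm1}]/(f_I)_I=\bigoplus_{d\in\Z}H_d$, graded by total degree, so that $H_0=K_0(\Omega)_\Q$. At a point whose coordinates are not all equal, $f_I$ is non-zero for $I=\{i\mid x_i=x_1\}$. So the elements $x_i/x_j$ are unipotent in $H_0$, and $H_0$ is local Artinian.

Let $u\in H_0$ be the unique unipotent $n$th root of $\prod_j(x_j/x_1)$. Then $\delta=x_1u\in H_1$ is a unit with $\delta^n=x_1\cdots x_n$. The quotient $\sigma(\delta)/\delta$ is unipotent and its $n$th power is $1$, so $\sigma(\delta)=\delta$. Multiplication by $\delta$ is therefore a $\sigma$-equivariant isomorphism $H_0\cong H_1$.

Apply the theorem of Dahmen and Micchelli to $L=\mathsf Q$ and the list consisting of $m/2$ copies of each root $\varepsilon_i-\varepsilon_j$, $i\neq j$. The admissible hyperplanes are $\sum_{i\in I}\chi_i=0$, so $J=(f_I)_I$. The zonotope $Z$ is $S_n$-invariant. Put $c=(1/n,\dots,1/n)$. The point $w=c-\varepsilon_1$ satisfies the hypothesis, because $|I|/n\notin\Z$. After multiplying by $x_1$, we find that $H_1$ has the basis
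\[
\{x^\chi\mid\chi\in\Z^n\cap(c+Z)\},
\]
which is permuted by $\sigma$. If $0<j<n$, the coordinate sum of an integer vector fixed by $\sigma^j$ is divisible by the order of $\sigma^j$, so it is not $1$. Thus $\sigma^j$ fixes no element of this basis.
\end{proof}

\subsection{Monodromy-invariant resolutions}

\begin{thm}\label{t:slice}
Let $\Lambda$ be a twisted NCCR of $R$ with a $\sigma$-semilinear algebra automorphism $\phi$. Then every orbit of $\phi$ on the isomorphism classes of indecomposable projective $\Lambda$-modules has exactly $n$ elements. Consequently, if a $\Lambda$-module $N$ is isomorphic to its twist by $\phi$, then $n$ divides $\rrk N$.
\end{thm}

\begin{proof}
By Lemma \ref{l:basic}, $\A=\Lambda|_U$ is Azumaya. Since $\Lambda$ is MCM and the complement of $U$ has codimension at least four, $H^0(U,\A)=\Lambda$ and $H^1(U,\A)=H^2(U,\A)=0$. Lemma \ref{l:lift}, with $\mathcal U=\Omega$, lifts $(\Lambda,\phi)$ to a pair $(\wt\Lambda,\wt\phi)$ over $\wt R$. The algebra $\wt\A=\wt\Lambda|_\Omega$ is Azumaya. Consider the maps
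\begin{equation}\label{e:chain}
K_0(\Lambda)\longleftarrow K_0(\wt\Lambda)\longrightarrow G_0(\Omega,\wt\A)\longrightarrow K_0(\Omega),
\end{equation}
where $G_0(\Omega,\wt\A)$ is the Grothendieck group of coherent $\wt\A$-modules. They are given by reduction, restriction, and forgetting the action of $\wt\A$, and they intertwine the twists by $\phi$, $\wt\phi$ and $\sigma$. We claim that all three are isomorphisms after tensoring with $\Q$.

The first is an isomorphism because idempotents lift.

For the second, note that $K_0(\wt\Lambda)$ is also the Grothendieck group of all $\wt\Lambda$-modules. By the localisation sequence, the map is surjective, and its kernel is generated by the modules supported outside $\Omega$. By Lemma \ref{l:geom}(b), such a module is killed by a power of $\prod_It_I$. So it has a finite filtration each of whose factors is killed by a single $t_I$. Now $t_I$ is a non-zero linear combination of $t_1,\dots,t_{n-1}$, so it begins a $\wt\Lambda$-regular sequence generating $\ft$. By \eqref{e:gldim}, the algebra $\wt\Lambda/t_I\wt\Lambda$ has finite global dimension. Its projective modules are of the form $P/t_IP$ with $P$ projective over $\wt\Lambda$, and the exact sequence
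\[
0\longrightarrow P\xrightarrow{\ t_I\ }P\longrightarrow P/t_IP\longrightarrow0
\]
shows that these have class zero in $K_0(\wt\Lambda)$. Hence every module killed by $t_I$ has class zero, and the second map is injective.

For the third, consider also the functor $\wt\A\otimes_\OO-$ in the opposite direction. Both composites act on Grothendieck groups as multiplication by $[\wt\A]\in K_0(\Omega)$. This is clear on $\OO_\Omega$-modules. For an $\wt\A$-module $\mathcal N$, the two actions of $\wt\A$ on $\wt\A\otimes_\OO\mathcal N$ are isomorphic, because the flip of $\wt\A\otimes\wt\A$ is conjugation by a global unit, the Goldman element. The class $[\wt\A]$ has non-zero rank, so it is invertible in the local ring $K_0(\Omega)_\Q$. This proves the claim.

Since $R$ is complete, $K_0(\Lambda)$ is free on the indecomposable projectives, and $\phi$ permutes this basis. By \eqref{e:chain} and Proposition \ref{p:trace}, $\phi^n$ acts trivially, while $\phi^j$ has trace zero for $0<j<n$. The trace of a permutation is its number of fixed points, so all orbits have $n$ elements. An invariant class is an integral combination of orbit sums. The reduced rank is an integer which is constant on each orbit, and the last assertion follows.
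\end{proof}

\begin{rem}
For $(g,n)=(2,2)$, the variety $Y$ is the $A_1$ surface singularity, and $H^1(U,\A)$ does not vanish. Theorem \ref{t:slice} then fails: both indecomposable reflexive modules are $\sigma$-invariant, and their sum gives an NCCR.
\end{rem}

\section{Quiver varieties with one vertex}\label{s:loop}

\subsection{The slice along the diagonal matrices}
Keep the hypotheses and notation of Section \ref{s:hyper}, and put $X=\mm(g,n)$. This is a normal variety with symplectic, hence Cohen--Macaulay, singularities \cite{CB03,BS}. Let $\fh$ be the space of diagonal matrices, and let $\fh^{\mathrm{reg}}$ be the subset with distinct entries. Let $X^\circ\subset X$ be the open set where $A_1$ has distinct eigenvalues. Ordering these eigenvalues defines an \'etale Galois cover $X'\to X^\circ$ with group $S_n$.

\begin{lem}\label{l:cover}
There is an $S_n$-equivariant isomorphism $X'\cong\fh^{\mathrm{reg}}\times\fh^{2g-1}\times Y$. On $\fh^{\mathrm{reg}}\times\fh^{2g-1}\times\{0\}$, the map to $X$ sends a tuple of diagonal matrices to its class.
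\end{lem}

\begin{proof}
On $X'$ we may conjugate $A_1$ to $\operatorname{diag}(z_1,\dots,z_n)$, which reduces the group to $T$. The off-diagonal part of the defining equation reads
\[
(z_i-z_j)(B_1)_{ij}=-\Big(\sum_{k\geq2}[A_k,B_k]\Big)_{ij},
\]
and it determines the off-diagonal entries of $B_1$. The diagonal part is $t_1=\dots=t_n=0$, which involves only the off-diagonal entries of $A_2,B_2,\dots,A_g,B_g$. The remaining diagonal entries are unconstrained and $T$-invariant.
\end{proof}

\subsection{Proof of Theorem \ref{t:loop}}
Let $R_0=\widehat\OO_{X,0}$, and let $\Lambda_0$ be a twisted NCCR of $R_0$. The ring $R_1=R_0\otimes_{\C[X]}\C[X']$ is \'etale over $R_0$, and $\sigma$ acts on it over $R_0$. By Lemma \ref{l:cover}, it is also a flat $\C[Y]$-algebra.

Let $\fm_Y$ be the ideal of the origin of $Y$. We claim that $\mathfrak q=\fm_YR_1$ is prime. The map $\fh^{2g}\to X$ is finite, and only the origin lies over the origin. Hence $R_0\otimes_{\C[X]}\C[\fh^{2g}]=\C[[\fh^{2g}]]$. By Lemma \ref{l:cover}, $R_1/\mathfrak q$ is obtained from this domain by inverting the discriminant of $A_1$, which proves the claim. The prime $\mathfrak q$ is $\sigma$-stable. Let $K$ be its residue field, and let $R$ be the completion of $(R_1)_{\mathfrak q}$.

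The ring $R$ has a $\sigma$-stable coefficient field containing $\C$. To see this, choose a coefficient field containing $\C$ in the complete local ring $R^\sigma$, whose residue field is $K^\sigma$. By Hensel's lemma it extends uniquely to a coefficient field of $R$, which is $\sigma$-stable by uniqueness.

We obtain an equivariant map $K\otimes_\C\C[Y]\to R$. Since $R$ is flat over $\C[Y]$ and has maximal ideal $\fm_YR$, this map induces an isomorphism of associated graded rings. It therefore identifies $R$, with its action of $\sigma$, with the ring so denoted in Section \ref{s:hyper}.

The ring $R$ is an unramified extension of a localisation of $R_0$. By Lemma \ref{l:basic}, $\Lambda=\Lambda_0\otimes_{R_0}R$ is a twisted NCCR of $R$. It carries the semilinear automorphism $\phi=1\otimes\sigma$. Choose a $\Lambda_0$-module $N_0$ of reduced rank $\ind\Lambda_0$. Then $N_0\otimes_{R_0}R$ has the same reduced rank and is isomorphic to its twist by $\phi$. By Theorem \ref{t:slice}, $n$ divides $\ind\Lambda_0$. \qed

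\subsection{Proof of Theorems \ref{t:k3} and \ref{t:char}}
In Theorem \ref{t:k3}, define $g$ by $2g=\dim\Ext^1(F,F)=\langle v,v\rangle+2$; for the existence of $F$, see \cite{KLS} and the references there. The differential graded Lie algebra controlling deformations of $F^{\oplus n}$ is formal \cite{BZ,BMM}. As a consequence, the formal neighbourhood of this point of $X$ is that of the origin in the Hamiltonian reduction of $\Ext^1(F,F)\otimes\operatorname{Mat}_n(\C)$ by $\GL_n$. This reduction is $\mm(g,n)$. In Theorem \ref{t:char}, the formal neighbourhood of the trivial representation is that of the origin in $\mm(g,n)$, by Goldman and Millson \cite{GM}. In both cases Theorem \ref{t:loop} and Lemma \ref{l:basic}(b) give the assertions for $(g,n)\neq(2,2)$.

For $(g,n)=(2,2)$, there is a projective symplectic resolution, by \cite{OG,LS} for sheaves and by \cite{BS2} for character varieties. Theorem \ref{t:kaledin} then applies. \qed

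\begin{rem}
Consider an additive or multiplicative quiver variety with arbitrary parameters and dimension vector $n\beta$. If $L$ is a stable representation of dimension $\beta$, the formal neighbourhood of $L^{\oplus n}$ is that of the origin in $\mm(p(\beta),n)$; see \cite{CB03,BS,KS}. So there is no NCCR near this point when $p(\beta),n\geq2$ and $(p(\beta),n)\neq(2,2)$. In the multiplicative case, the absence of a symplectic resolution was proved in \cite{ST}.
\end{rem}

\section{General dimension vectors}\label{s:general}

\subsection{Canonical decomposition}\label{ss:quiver}
Let $\mu$ be the moment map for $\GL(\alpha)$ acting on the representations of dimension $\alpha$ of the doubled quiver. For $\lambda\in\C^{Q_0}$ with $\lambda\cdot\alpha=0$, put $\mm_\lambda(Q,\alpha)=\mu^{-1}(\lambda)/\!/\GL(\alpha)$, with its reduced structure. Let $\Sigma_\lambda$ be the set of dimension vectors for which the fibre over $\lambda$ contains a simple representation. We use the following results of Crawley-Boevey.
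\begin{itemize}
\item A positive root $\beta$ with $\lambda\cdot\beta=0$ lies in $\Sigma_\lambda$ if no smaller positive root is orthogonal to $\lambda$. If $\alpha\in\Sigma_0$, then $\mu$ is flat as a map to the elements of total trace zero, and $\mu^{-1}(0)$ is reduced and irreducible. A divisible element $\alpha$ of $\Sigma_0$ has $p(\alpha)>1$. See \cite{CB01}.
\item Every $\alpha$ has a \emph{canonical decomposition} $\alpha=\sum n_i\alpha^{(i)}$ into distinct elements of $\Sigma_0$, of which every other decomposition into elements of $\Sigma_0$ is a refinement. One has
\[
\mm_0(Q,\alpha)\cong\prod_iS^{n_i}\mm_0(Q,\alpha^{(i)}),
\]
and $n_i=1$ whenever $p(\alpha^{(i)})>1$. See \cite{CB02}.
\item If $L\in\mu^{-1}(\lambda)$ is simple of dimension $\beta$, then $\mm_\lambda(Q,n\beta)$ near $L^{\oplus n}$ is \'etale locally isomorphic to $\mm(p(\beta),n)$ near the origin. See \cite{CB03}.
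\end{itemize}

\subsection{Singularities in codimension two}
A general quiver variety is singular in codimension two, so Lemma \ref{l:lift} cannot be applied to its smooth locus. We shall apply it to a resolution of these singularities, using the next lemma.

\begin{lem}\label{l:product}
Let $\Gamma\subset\SL_2(\C)$ be finite, acting on the first two variables of $P=\C[[u,v,s_1,\dots,s_k]]$. Let $M$ be a reflexive $P^\Gamma$-module such that $\End(M)$ is MCM. Then $M\cong M_0[[s_1,\dots,s_k]]$ for a reflexive $\C[[u,v]]^\Gamma$-module $M_0$.
\end{lem}

\begin{proof}
Suppose that $k\geq1$. The $\Gamma$-equivariant reflexive $P$-module $N=(M\otimes_{P^\Gamma}P)^{\vee\vee}$ satisfies $N^\Gamma=M$. It is locally free outside a $\Gamma$-stable closed set of codimension at least three. Let $W\subset\Spec P^\Gamma$ be the complement of the image of this set.

Over an affine open subset of $W$, the module $N$ is projective, so it has an operator satisfying the Leibniz rule for $\partial/\partial s_k$. Averaging over $\Gamma$ gives such an operator on $M$. The differences of these local operators define a class in $H^1(W,\End(M))$, and this group vanishes because $\End(M)$ is MCM. So there is an operator $\nabla$ on $M=H^0(W,M)$ satisfying the same rule.

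The series $\sum_j(-s_k)^j\nabla^j/j!$ projects $M$ onto $M'=\ker\nabla$, and Taylor expansion gives $M\cong M'[[s_k]]$. The module $M'$ is again reflexive with MCM endomorphism ring. We conclude by induction on $k$.
\end{proof}

\subsection{Passing to a generic deformation}

\begin{prop}\label{p:sigma}
Let $\alpha=n\beta\in\Sigma_0$, with $\beta$ indivisible, $n\geq2$ and $(p(\beta),n)\neq(2,2)$. Then $X=\mm_0(Q,\alpha)$ has no NCCR.
\end{prop}

\begin{proof}
Put $g=p(\beta)$. Since $\alpha$ is an imaginary root with $p(\alpha)>1$, the vector $\beta$ is a root and $g\geq2$. Choose $\theta\in\Z^{Q_0}$ such that, among the vectors $0<\gamma\leq\alpha$, exactly the multiples of $\beta$ are orthogonal to $\theta$. Let $\mathcal X$ be the affine quotient of
\[
\{(x,s)\mid\mu(x)=s\theta,\ s\in\C\},
\]
and let $\mathcal X^\theta\to\mathcal X$ be the GIT quotient for the stability parameter $\theta$. Both are flat over the $s$-line. Over $s=0$ we obtain a morphism $\pi\colon X^\theta\to X$. By \cite{BS}, $X$ has symplectic singularities, $\pi$ is projective, birational and crepant, and $X^\theta$ is terminal.

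There is a closed subset $Z\subset X$ of codimension at least four, outside which $X$ is formally locally the product of $\C^2/\Gamma$ and a smooth variety, for some finite $\Gamma\subset\SL_2(\C)$; see \cite{Na}. The only projective crepant terminal model of such a product is given by the minimal resolution of $\C^2/\Gamma$. This describes $\pi$ on $U=\pi^{-1}(X\setminus Z)$.

Suppose that $\Lambda=\End(M)$ is an NCCR of $X$, and put $\mathcal E=(\pi^*M)^{\vee\vee}|_U$. By Lemma \ref{l:product} and \cite{AV}, formally locally over $X\setminus Z$, the sheaf $\mathcal E$ is the pullback of a direct sum of tautological bundles on the minimal resolution. In particular it is locally free. By the McKay correspondence \cite{KV}, the Azumaya algebra $\A=\mathcal End(\mathcal E)$ satisfies $\pi_*\A=\Lambda|_{X\setminus Z}$ and $R^i\pi_*\A=0$ for $i>0$. As $\Lambda$ is MCM and $Z$ has codimension at least four, we get
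\[
H^0(U,\A)=\Lambda,\qquad H^1(U,\A)=H^2(U,\A)=0 .
\]
Let $\wt R$ be the $s$-adic completion of $\C[\mathcal X]$, and let $\mathcal U$ be the complement of $\pi^{-1}(Z)$ in $\mathcal X^\theta\times_{\mathcal X}\Spec\wt R$. Lemma \ref{l:lift} gives a twisted NCCR $\wt\Lambda$ of $\wt R$ of index one.

It remains to find a point of $\Spec\wt R$ at which this is impossible. Write $\mm(g,n)=\C^{2g}\times\mm'$, where $\mm'$ is defined using traceless matrices; it is defined over $\Q$. By the choice of $\theta$ we have $\beta\in\Sigma_\theta$. So $\mm_\theta(Q,\alpha)$ has a point near which it is \'etale locally $\C^{2g}\times\mm'$. Let $D\subset\mm_\theta(Q,\alpha)$ be an irreducible subvariety corresponding to $\C^{2g}\times\{0\}$. Scaling representations defines an \'etale map
\[
\mm_\theta(Q,\alpha)\times\C^\times\longrightarrow\mathcal X,\qquad(x,c)\longmapsto(cx,c^2).
\]
Let $\eta\in\mathcal X$ be the image of the generic point of $D\times\C^\times$. Then $\OO_{\mathcal X,\eta}$ has an unramified extension which is the complete local ring at the origin of $\mm'$ over some field.

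The closure of $\eta$ is stable under scaling, so it meets $s=0$. Hence some prime of $\wt R$ lies over $\eta$; let $\fp$ be a minimal one. The map $\C[\mathcal X]\to\wt R$ has regular fibres, so $\wt R_\fp$ is a second unramified extension of $\OO_{\mathcal X,\eta}$. All the residue fields involved have the cardinality of $\C$. Thus the two extensions have a common complete unramified extension whose residue field is isomorphic to $\C$. This ring is isomorphic to $\widehat\OO_{\mm',0}$.

By Lemma \ref{l:basic}(b), $\wt\Lambda$ induces a twisted NCCR of $\widehat\OO_{\mm',0}$ of index one. Adjoining $2g$ formal variables gives one for $\widehat\OO_{\mm(g,n),0}$. This contradicts Theorem \ref{t:loop}.
\end{proof}

\subsection{Proof of Theorem \ref{t:quiver}}
Condition (c) implies (b) by \cite{BS}, and (b) implies (a) by Theorem \ref{t:kaledin}.

Suppose that (a) holds and that a summand $\gamma$ of the canonical decomposition violates (c). Then $p(\gamma)>1$, so $\mm_0(Q,\alpha)\cong\mm_0(Q,\gamma)\times X''$ for an irreducible variety $X''$. Let $K$ be an algebraic closure of the function field of $X''$. By Lemma \ref{l:basic}(b), the NCCR restricts to an NCCR of $\mm_0(Q,\gamma)$ over $K$. This variety is defined over $\Q$, and $K\cong\C$ as an abstract field. So $\mm_0(Q,\gamma)$ has an NCCR over $\C$, contrary to Proposition \ref{p:sigma}. \qed

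\section{Open questions and future directions}\label{s:open}

\subsection{Twisted resolutions}
Theorem \ref{t:loop} gives a necessary condition on a twisted NCCR. We have not shown that one exists.

\begin{ques}
For $g,n\geq2$, does $\mm(g,n)$ have a twisted NCCR of index exactly $n$?
\end{ques}

The weight one window used in Proposition \ref{p:trace} is invariant under all of $S_n$, so monodromy on the slice gives no evidence against this. A natural place to look is the quasi-BPS category of \cite{PT} with weight coprime to $n$, for which one would need a suitable tilting object.

\subsection{Other symplectic singularities}
Theorem \ref{t:quiver} fails for general symplectic singularities, as finite quotients show. In the proof of Proposition \ref{p:sigma}, an NCCR of $X$ forces one to exist for a singularity of the terminalisation $X^\theta$, although that singularity need not occur on $X$.

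\begin{ques}
Let $X$ be a conical symplectic singularity with $\Q$-factorial terminalisation $X'$. Does $X$ have an NCCR if and only if every complete local ring of $X'$ has one?
\end{ques}

\end{document}
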